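# Three cards suffice: logarithmic mixing of dependent riffle and shelf shuffles, and a proof of Oliveira's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a shuffle that contains many fair two-card switches, and in which cards that meet tend to separate. We prove that the whole deck mixes in $O(T+\log n)$ steps, where $T$ is the time needed to mix three cards to polynomial accuracy. There are three consequences. Riffle and shelf shuffles with dependent choices, including Diaconis's Markovian riffle, mix in $\Theta(\log n)$ steps. The Thorp shuffle mixes in $\Theta(\log n)$ steps for every even $n$. The interchange process on any weighted graph with spectral gap $\gamma$ mixes in time $O(\gamma^{-1}\log n)$, as conjectured by Oliveira.

## 1. Results

A *shuffle* is a random permutation $\sigma\in S_n$. It moves the card in position $x$ to position $\sigma(x)$. For independent copies $\sigma_r$, put $X_t=\sigma_t\cdots\sigma_1$. Cards are named by their initial positions. With $U$ the uniform law, let

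$$d(t)=\|\mathcal L(X_t)-U\|_{\rm TV},\qquad \operatorname{sep}(t)=\max_g\big(1-n!\,\mathbb P(X_t=g)\big).$$

Then $d(t)\le\operatorname{sep}(t)$, and neither distance changes if $\sigma$ is replaced by $\sigma^{-1}$. The mixing time $t_{\rm mix}$ is the first $t$ with $d(t)\le1/4$.

### 1.1 Riffle and shelf shuffles

Fix $q\ge2$ piles, each designated *kept* or *reversed*. Given a random word $\xi\in[q]^n$, put the card in position $x$ into pile $\xi_x$. Keep or reverse the order within each pile as designated, and stack the piles in the order $1,\dots,q$. We call this a *sorting shuffle*. Two kept piles give the inverse of a riffle shuffle. With $2m$ alternating piles it is the $m$-shelf casino machine of Diaconis, Fulman and Holmes [DFH].

When the letters are independent and uniform, there are exact formulas for the law of $X_t$ [BD, DFH]. Cutoff is known in that case [BD, CO], for certain biased independent letters [S, T], and for general cuts followed by a uniform interleaving [SSW].

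Real shuffles have dependent letters: amateurs drop clumps, and dealers tend to alternate. Diaconis [D] proposed taking $\xi$ to be a Markov chain. The best previous bound for this model is $O(\log^4n)$, proved by Jonasson and Morris [JM] for symmetric two-state chains.

The *type* of a word consists of its first letter, its last letter, and its transition counts $N_{ij}=\#\{x:\xi_x=i,\ \xi_{x+1}=j\}$. Call the law of $\xi$ *$\varepsilon$-admissible* if:

- **(R1)** words of the same type are equally likely;
- **(R2)** $\mathbb P(\min_{i,j}N_{ij}\ge\varepsilon n)\ge1-n^{-\varepsilon}$;
- **(R3)** $\mathbb P(\xi_1=i,\ \xi_n=j)\ge\varepsilon$ for all $i,j$.

Condition (R1) is the partial exchangeability of Diaconis and Freedman [DF].

**Theorem 1.** *For every $q\ge2$ and $\varepsilon>0$ there are $C,n_0$ such that every $\varepsilon$-admissible sorting shuffle of $n\ge n_0$ cards has $\operatorname{sep}(t)\le1/n$ for $t\ge C\log n$. Consequently $t_{\rm mix}=\Theta(\log n)$.*

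This covers every stationary Markov word with a fixed positive transition matrix. It also covers riffles with an arbitrary nondegenerate cut and an interleaving weighted by its number of clumps (§5.4).

### 1.2 The Thorp shuffle

For even $n$, cut the deck exactly in half. Pair the corresponding cards of the two halves, and drop each pair in an order decided by a fair coin. OpenAI [OAI] recently proved $t_{\rm mix}=\Theta(\log n)$ when $n$ is a power of two, using the hypercube structure of that case. For general even $n$, the best previous bound is Morris's $O(\log^4n)$ [M2].

**Theorem 2.** *There is an absolute $C$ such that, for all sufficiently large even $n$, the Thorp shuffle has $\operatorname{sep}(t)\le1/n$ for $t\ge C\log n$. Consequently $t_{\rm mix}=\Theta(\log n)$.*

The lower bounds in Theorems 1 and 2 follow by counting. At most $q^{nt}$, respectively $2^{nt/2}$, of the $n!$ orders can occur at time $t$.

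### 1.3 The interchange process

Put one card on each vertex of a connected graph with symmetric weights $w_{xy}\ge0$. Exchange the cards at $x$ and $y$ at rate $w_{xy}$. Let $\gamma$ be the spectral gap of the random walk performed by one card.

Oliveira [O] conjectured that $t_{\rm mix}\le C\gamma^{-1}\log n$, which is the order of the mixing time of $n$ independent walks. See [HS, Conjecture 1] and [A, Conjecture 1.6] for this formulation. For regular graphs, Alon and Kozma [AK] proved the bound with the mixing time of the walk in place of $\gamma^{-1}$. This gives $O(\log^2n)$ on bounded-degree expanders. Hermon and Salez [HS] proved the conjecture for products of graphs of fixed size. Alon [A] recently reduced it to a conjectural spectral comparison. For unlabelled particles, see [O, HP, A].

**Theorem 3.** *There is an absolute $C$ such that, on every connected weighted graph with $n\ge2$ vertices and for every $0<\varepsilon<1$, the interchange process satisfies*

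$$\operatorname{sep}(t)\le\varepsilon\qquad\text{for }t\ge C\gamma^{-1}\log(n/\varepsilon).$$

### 1.4 The general theorem

A *wiring* is a pair $(\theta,M)$, where $\theta\in S_n$ and $M$ is a set of disjoint pairs of positions, called *switches*. A *switch shuffle* first draws a wiring from an arbitrary law. It then tosses an independent fair coin for each switch and outputs $\sigma=\theta h$, where $h$ transposes the pairs whose coins show heads. This is a form of Morris's Monte shuffle [M2].

Write $\tau_e$ for the transposition of a pair $e$. Suppose a random pair $(\sigma,M)$ satisfies

$$\mathbb P(\sigma=g,\,M=m)=\mathbb P(\sigma=g\tau_e,\,M=m)\qquad\text{for all }g,\ m,\ e\in m.\tag{1}$$

Then it has the law of a switch shuffle: take $\theta=\sigma$.

Cards $a,b$ *meet at step $r$* if $\{X_{r-1}a,X_{r-1}b\}\in M_r$. Define the matrix

$$Z_t(x,z)=\mathbb P\big(\text{card $x$ meets the same card at steps $1$ and $t+1$, and }X_{t+1}x=z\big).$$

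Unmarked norms are Euclidean norms and the associated operator norms.

**Theorem 4.** *For every $\alpha\in(0,1)$ there are $C,n_0$ with the following property. Suppose a switch shuffle of $n\ge n_0$ cards satisfies:*

- **(H1)** *all but at most $n^{1-\alpha}$ positions belong to a switch with probability at least $\alpha$;*
- **(H2)** *$\|Z_t\|\le\alpha^{-1}e^{-\alpha t}$ for $1\le t\le\alpha\log n$;*
- **(H3)** *at time $T$, the positions of any three cards are within $n^{-\alpha}$ in total variation of a uniform triple of distinct positions.*

*Then $\operatorname{sep}(t)\le1/n$ for $t\ge C(T+\log n)$.*

Each hypothesis becomes weaker as $\alpha$ decreases.

**Method and credit.** We reveal the trajectories of some cards and study the conditional law of another. This idea appears in [M1, HMR]. The plan of first mixing a large random subset of the cards, and the Fourier lemma that then gives the whole deck (Lemma 8), are from [OAI]. We include a proof of that lemma.

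The main new step is a contraction estimate for the conditional law that uses no geometry (Lemmas 5 and 6). The conditional motion of a card depends on the entire set of unrevealed cards. Three-card mixing shows that each *single* card has very small influence on the relevant second-moment matrix. Concentration then makes the off-diagonal entries of that matrix nearly constant, for almost every unrevealed set.

### 1.5 Results used

We use two substantial published theorems.

- **Caputo–Liggett–Richthammer [CLR].** The interchange process on a weighted graph has the same spectral gap as the one-card walk.
- **Liebeck–Shalev [LS, Theorem 2.6].** The dimensions of the irreducible representations of $S_n$ satisfy $\sum_\rho d_\rho^{-1}=2+O(1/n)$.

We also use the Azuma and McDiarmid inequalities, the bound $d(kt)\le(2d(t))^k$ for Markov chains, and submultiplicativity of separation (see [LP] for the last two). The *Schur test* says that a nonnegative matrix with row sums at most $a$ and column sums at most $b$ has norm at most $\sqrt{ab}$.

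The one-card transition matrix is doubly stochastic, so the column sums of $Z_t$ are at most $1$. Hence

$$\|Z_t\|^2\le\max_x\mathbb P(\text{card $x$ meets the same card at steps $1$ and $t+1$}).\tag{2}$$

## 2. Proof of Theorem 4

In this section constants depend only on $\alpha$, and $n$ is large.

Put $T'=\lceil6/\alpha\rceil T$. At time $T'$ the three-card distance is at most $n^{-5}$. Therefore, for $k\le3$ and any two $k$-tuples $\mathbf x,\mathbf y$ of distinct positions,

$$\mathbb P(X_{T'}\mathbf x=\mathbf y)=\frac{1\pm n^{-2}}{n(n-1)\cdots(n-k+1)}\le\frac2{n^k}.\tag{3}$$

We will use the following observation twice.

> **(∗)** Condition on all wirings, on all coins of a specified set of steps, and on the trajectories of a specified set of cards. In the other steps, the coins of the switches not visited by those cards remain independent and fair.

Indeed, given the wirings, a trajectory determines the coins along it and is forced by them. So the conditioning just fixes the values of certain coins.

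### 2.1 A walk on the cards

Choose an integer $L$ so large that

$$\eta:=2(\alpha^{-1}e^{-\alpha L})^{1/2}\quad\text{satisfies}\quad\eta^{\alpha/8}\le1/4.$$

Put $s=\lfloor\min(\alpha/L,1/10)\log n\rfloor$. Then $sL\le\alpha\log n$ and $2^s\le n^{0.1}$.

Run $sL$ shuffles. For $1\le r\le s$, call step $1+(r-1)L$ *round $r$*. Call the other steps *idle*.

Given these shuffles and a set $A$ of cards, define the *$A$-walk* as follows. It starts at a card of $A$ and has its own independent fair coin for each round. If its current card meets a card of $A$ in that round, and its coin shows heads, it jumps to that card. Otherwise it stays.

Let $k_A(a,b)$ be the probability that the $A$-walk from $a$ ends at $b$, averaged over the shuffles as well as the walk's coins. A *$p$-random set* contains each element independently with probability $p$.

**Lemma 5.** *There is $c_1>0$ such that, if $A$ is $p$-random with $p\ge1/7$, then*

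$$\frac1n\sum_a\mathbb E\,k_{A\cup\{a\}}(a,a)\le n^{-c_1}.$$

*Proof.* Take $a$ uniform, with $a$, $A$ and the shuffles independent.

*Step 1: card $a$ has many meetings.* Its position is uniform at each time. So the probability that it starts some round in a position excepted by (H1) is at most $sn^{-\alpha}$. The number of rounds in which it either starts in such a position or meets a card stochastically dominates $\mathrm{Bin}(s,\alpha)$. Thus, outside an event of probability at most $sn^{-\alpha}+e^{-\alpha s/8}$, card $a$ meets a card in at least $\alpha s/2$ rounds.

*Step 2: loops are rare.* For rounds $u<v$, call the integer interval $[u,v]$ a *loop* if there are cards $b_u,\dots,b_{v-1}$, all different from $a$, such that:

- $a$ meets $b_u$ in round $u$ and meets $b_{v-1}$ in round $v$;
- for $u<r<v$, either $b_r=b_{r-1}$ or these two cards meet in round $r$.

Call $[u,v]$ a *simple loop* if $a$ meets the same card in rounds $u$ and $v$. A simple loop is a loop.

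Fix disjoint intervals $I_i=[u_i,v_i]$, with $u_i<v_i$, containing $\ell$ rounds in total. We claim that

$$\mathbb P(\text{all $I_i$ are loops})\le2^\ell\,\mathbb P(\text{all $I_i$ are simple loops})\le\eta^\ell.\tag{4}$$

For the first inequality, condition on $a$, its trajectory, all wirings, and all coins of idle steps. In terms of positions, a loop is a route with the following description. It leaves the round-$u$ switch of $a$ by the output that $a$ does not use. It enters the round-$v$ switch of $a$ by the input that $a$ does not use. In between it follows the idle steps and the wirings, and at a switch in a round it may take any output not taken by $a$.

The conditioning determines whether such a route exists. If one exists for every $I_i$, choose one for each. Together they pass through at most $\ell$ unrevealed switches, all distinct. By (∗), with probability at least $2^{-\ell}$ the coins of these switches agree with the routes. An actual card then follows each route, so every $I_i$ is a simple loop.

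For the second inequality, note that disjoint intervals use disjoint sets of steps. Summing over the positions of $a$ before and after each interval gives

$$\mathbb P(\text{all $I_i$ are simple loops})=n^{-1}\langle\mathbf1,D\mathbf1\rangle,$$

where $D$ is a product of the matrices $Z_{L(v_i-u_i)}$ and powers of the one-card transition matrix. These powers have norm $1$. Since $v_i-u_i\ge|I_i|/2$, hypothesis (H2) gives

$$\|D\|\le\prod_i\alpha^{-1}e^{-\alpha L(v_i-u_i)}\le(\alpha^{-1}e^{-\alpha L})^{\ell/2}.$$

This proves (4).

A family of disjoint intervals of this kind is determined by its set of endpoints, so there are at most $2^s$ families. By (4), outside an event of probability at most $2^s4^{-s}$, every family of disjoint loops covers fewer than $\alpha s/8$ rounds.

Now take a minimal collection of loops covering the union of all loops, and order it by left endpoints. Its odd-numbered members are pairwise disjoint, and so are its even-numbered members. Outside the exceptional event, the union of all loops therefore contains fewer than $\alpha s/4$ rounds.

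*Step 3: returning is unlikely.* Call a round *clean* if it lies in no loop and $a$ meets a card in it. Outside the exceptional events of Steps 1 and 2, there are at least $\alpha s/4$ clean rounds. The partners of $a$ in these rounds are distinct, because a repetition creates a simple loop.

Each completed excursion of the walk away from $a$ spans a loop. So a walk that ends at $a$ must be at $a$, and stay there, in every clean round. Its coin must show tails in every clean round whose partner lies in $A$. Given $a$ and the shuffles, this has probability at most $(1-p/2)^{\alpha s/4}$.

The average return probability is thus at most

$$sn^{-\alpha}+e^{-\alpha s/8}+2^{-s}+(13/14)^{\alpha s/4}\le n^{-c_1}.\qquad\square$$

### 2.2 Contraction for almost every set

Let $Y$ have the law of $X_{T'}$. For $B\subseteq[n]$ and $x,y\in B$, define

$$K_B(x,y)=\mathbb E_Y\,k_{YB}(Yx,Yy).$$

**Lemma 6.** *There is $c_2>0$ with the following property. Let $B$ be a uniform $m$-subset of $[n]$, where $m\ge n/7$. With probability at least $1-n^{-20}$,*

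$$\langle f,K_Bf\rangle\le n^{-c_2}\|f\|^2\qquad\text{for all }f\in\mathbb R^B\text{ with }\textstyle\sum_xf(x)=0.$$

*Proof.* First let $B$ be $p$-random with $p=m/n$. For $x,y\in[n]$, put $F_{xy}(B)=K_{B\cup\{x,y\}}(x,y)$.

*Means.* Let $\bar k(a,b)=\mathbb E\,k_{B\cup\{a,b\}}(a,b)$. The image of $B$ under any fixed permutation is again $p$-random. Hence $\mathbb EF_{xy}=\mathbb E\,\bar k(Yx,Yy)$. Let $\kappa\in[0,1]$ be the average of $\bar k(a,b)$ over $a\ne b$. By (3) and Lemma 5,

$$|\mathbb EF_{xy}-\kappa|\le n^{-2}\quad(x\ne y),\qquad\mathbb EF_{xx}\le2n^{-c_1}.$$

*Influences.* Given the $sL$ shuffles, let $\mathcal C(a)$ be the set of cards that the $[n]$-walk from $a$ can visit. The reachable set at most doubles in each round, so $|\mathcal C(a)|\le2^s\le n^{0.1}$.

Given the shuffles, every $A$-walk from $a$ stays in $\mathcal C(a)$, and its law depends on $A$ only through $A\cap\mathcal C(a)$. So changing the membership of a card $b'\notin\{a,b\}$ changes $k_A(a,b)$ by at most $\mathbb P(b,b'\in\mathcal C(a))$.

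Let $x,y,z$ be distinct. By (3), changing the membership of $z$ in $B$ changes $F_{xy}$ by at most

$$\frac2{n^3}\sum_{a,b,b'}\mathbb P\big(b,b'\in\mathcal C(a)\big)\le2n^{-1.8}.$$

Similarly, changing the membership of any $z\ne x$ changes $F_{xx}$ by at most

$$\frac2{n^2}\sum_{a,b'}\mathbb P\big(b'\in\mathcal C(a)\big)\le2n^{-0.9}.$$

The memberships of $x$ and $y$ do not affect $F_{xy}$.

*Concentration.* By McDiarmid's inequality, each of the events

$$|F_{xy}-\mathbb EF_{xy}|>n^{-1.2}\quad(x\ne y),\qquad|F_{xx}-\mathbb EF_{xx}|>n^{-0.3}$$

has probability at most $2\exp(-n^{0.2}/2)$. Also $\mathbb P(|B|=m)\ge1/(n+1)$, because $m$ is the mode of $|B|$. So, conditionally on $|B|=m$, with probability at least $1-n^{-20}$ none of these events occurs.

In that case, let $f\in\mathbb R^B$ have sum zero. Then $\sum_{x\ne y}f(x)f(y)=-\|f\|^2$, and so

$$
\begin{aligned}
\langle f,K_Bf\rangle&\le(2n^{-c_1}+n^{-0.3})\|f\|^2-\kappa\|f\|^2+2n^{-1.2}\|f\|_1^2\\
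&\le(2n^{-c_1}+n^{-0.3}+2n^{-0.2})\|f\|^2.\qquad\square
\end{aligned}
$$

### 2.3 Mixing most of the cards

Let $\Delta_t(A)$ be the total variation distance between the restriction of $X_t$ to $[n]\setminus A$ and a uniform injection.

**Lemma 7.** *There is a time $t_1$ with $\alpha^{-1}\log n\le t_1\le C(T+\log n)$ such that, for every $m\ge n/7$, a uniform $m$-subset $A$ satisfies $\mathbb E\Delta_{t_1}(A)\le n^{-3}$.*

*Proof.* A *block* consists of $T'$ idle steps followed by the $sL$ steps of §2.1.

*One block.* Let $W$ be the permutation produced by a block. Fix a set $B$, and call the cards starting in $B$ *hidden*. The *record* $\mathcal R$ of the block consists of all wirings, all coins of idle steps, and the trajectories of all cards that are not hidden.

The record determines the set $WB$. The unrevealed coins are exactly those of the switches at which two hidden cards meet in a round. By (∗), they are conditionally independent and fair. The matrix

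$$Q(x,z)=\mathbb P(Wx=z\mid\mathcal R),\qquad x\in B,\ z\in WB,$$

is doubly stochastic.

Construct a second run of the block, with permutation $W'$, by reversing each unrevealed coin independently with probability $1/2$. Given $\mathcal R$, the permutations $W$ and $W'$ are independent and have the same law. Therefore

$$\mathbb E\sum_zQ(x,z)Q(y,z)=\mathbb P(W'x=Wy).$$

Follow card $x$ in the second run, and note which card occupies the same position in the first run. This card changes exactly at a switch whose coin was reversed, where it is replaced by its partner. It therefore performs the walk of §2.1 on the hidden cards. Averaging over the first $T'$ steps gives $\mathbb P(W'x=Wy)=K_B(x,y)$. Thus, for every row vector $f\in\mathbb R^B$,

$$\mathbb E\|fQ\|^2=\langle f,K_Bf\rangle.\tag{5}$$

*Several blocks.* Choose a uniform $m$-set $A$ and a uniform $a\in A$, independently of the shuffles. Run successive blocks with the cards of $A$ hidden. Let $\mathcal F_j$ be generated by $A$, $a$ and the first $j$ records. Let $B_j$ be the set of positions of the hidden cards after $j$ blocks. It is $\mathcal F_j$-measurable, and its unconditional law is uniform on $m$-sets.

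Let $f_j$ be the conditional law, given $\mathcal F_j$, of the position of $a$ after $j$ blocks, minus the uniform law on $B_j$. It has sum zero and $\|f_j\|\le1$.

The next block is independent of the past, and its record depends on the past only through $B_j$. Hence $f_{j+1}=f_jQ_{j+1}$, where $Q_{j+1}$ is the matrix $Q$ of that block. By (5) and Lemma 6,

$$\mathbb E\|f_{j+1}\|^2\le n^{-c_2}\,\mathbb E\|f_j\|^2+n^{-20}.$$

The dependence between $f_j$ and $B_j$ is harmless, because Lemma 6 holds for all $f$ simultaneously.

Choose a constant integer $J\ge10/c_2$ so large that $t_1:=J(T'+sL)\ge\alpha^{-1}\log n$. Then $\mathbb E\|f_J\|^2\le2n^{-10}$, so $\mathbb E\|f_J\|_1\le n^{-4}$.

By convexity, this bound persists if we condition only on $A$, $a$ and the final positions of the cards outside $A$. That conditional law of $X_{t_1}a$ is thus at expected total variation distance at most $n^{-4}$ from the uniform law on the remaining positions.

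*Revealing cards in order.* For a tuple $(V_1,\dots,V_k)$ of distinct positions, the distance from a uniform such tuple is at most

$$\sum_{i\le k}\mathbb E\,\big\|\mathcal L(V_i\mid V_1,\dots,V_{i-1})-\mathrm{Unif}\big([n]\setminus\{V_1,\dots,V_{i-1}\}\big)\big\|_{\rm TV}.$$

This follows by replacing the conditional laws with uniform ones, one at a time, starting from the last.

Apply this to the final positions of the first $n-m$ cards in a uniformly random ordering, and average over the ordering. Each term involves a uniform hidden set of size at least $n/7$, so each is at most $n^{-4}$. $\square$

### 2.4 From most cards to all cards

**Lemma 8** ([OAI]). *Let $A_1,\dots,A_6$ partition $[n]$, and put $\beta=\sum_i\Delta_t(A_i)+|\mathbb E\operatorname{sgn}X_t|$. Then $d(6t)\le C(\beta+n^{-1/2})$ for an absolute constant $C$.*

*Proof.* Let $\mu$ be the law of $X_t$ and let $H_i=\mathrm{Sym}(A_i)$. Knowing the restriction of $g$ to $[n]\setminus A_i$ is the same as knowing the coset $gH_i$. The cosets with $\mu(gH_i)>2U(gH_i)$ therefore have total $\mu$-mass at most $2\Delta_t(A_i)$.

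Delete these cosets for every $i$. This leaves a measure $\nu\le\mu$ of mass $1-\zeta$, with $\zeta\le2\beta$, such that $\nu(gH_i)\le2U(gH_i)$ for all $g$ and $i$.

Let $\rho$ be an irreducible unitary representation on a space $V$ of dimension $d$. Put $\hat\nu(\rho)=\sum_g\nu(g)\rho(g)$. Decompose $V$ orthogonally into irreducibles of $H_1\times\cdots\times H_6$. Each is a tensor product of six factors, one of which has dimension at most $d^{1/6}$. Grouping them accordingly gives an orthogonal decomposition $V=\bigoplus_iV_i$, in which every irreducible $H_i$-constituent of $V_i$ has dimension at most $d^{1/6}$.

For $v\in V_i$, let $E=\operatorname{span}\{\rho(h)v:h\in H_i\}$. Its dimension is at most that of the image of $\mathbb C[H_i]$ in $\operatorname{End}(V_i)$. Summing over the irreducibles $\psi$ of $H_i$ and using [LS],

$$\dim E\le\sum_{d_\psi\le d^{1/6}}d_\psi^2\le d^{1/2}\sum_\psi d_\psi^{-1}\le Cd^{1/2}.$$

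Let $\Pi_g$ be the orthogonal projection onto $\rho(g)E$. It depends only on $gH_i$. By Schur's lemma, its uniform average is $(\dim E/d)I$. For a unit vector $w$, Cauchy–Schwarz gives

$$|\langle\hat\nu(\rho)v,w\rangle|^2\le\|v\|^2\sum_g\nu(g)\|\Pi_gw\|^2\le2\|v\|^2\,\frac{\dim E}{d}.$$

Adding the six components, we obtain $\|\hat\nu(\rho)\|^2\le Cd^{-1/2}$.

Now Cauchy–Schwarz, Plancherel's formula and [LS] give

$$
\begin{aligned}
\|\nu^{*6}-(1-\zeta)^6U\|_1^2&\le\sum_{\rho\ne\rm triv}d_\rho^2\,\|\hat\nu(\rho)\|^{12}\\
&\le|\hat\nu(\operatorname{sgn})|^{12}+C\sum_{d_\rho>1}d_\rho^{-1}\le(3\beta)^2+C/n.
\end{aligned}
$$

The last step uses $|\hat\nu(\operatorname{sgn})|\le\min(1,3\beta)$. Restoring the deleted mass costs at most $12\zeta$ in $\ell^1$. $\square$

**Proof of Theorem 4.** Take a uniformly random partition of $[n]$ into six parts of sizes $\lfloor n/6\rfloor$ or $\lceil n/6\rceil$. By Lemma 7, some such partition has $\sum_i\Delta_{t_1}(A_i)\le6n^{-3}$.

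Given the wirings, the sign of $X_{t_1}$ is uniform as soon as one switch is present. By (H1), $|\mathbb E\operatorname{sgn}X_{t_1}|\le(1-\alpha)^{t_1}\le1/n$. Lemma 8 now gives $d(6t_1)\le Cn^{-1/2}$. Hence $d(18t_1)\le1/(2n)$.

Finally, $\operatorname{sep}(2t)\le2d(t)$ for any shuffle. To see this, put $\varphi(g)=\min(1,n!\,\mathbb P(X_t=g))$, which has uniform mean $1-d(t)$. Then

$$n!\,\mathbb P(X_{2t}=g)\ge\frac1{n!}\sum_h\varphi(gh^{-1})\varphi(h)\ge1-2d(t),$$

because $ab\ge a+b-1$ for $a,b\in[0,1]$. Thus $\operatorname{sep}(36t_1)\le1/n$. $\square$

## 3. Oliveira's conjecture

We first give a spectral form of Theorem 4.

**Corollary 9.** *Suppose a switch shuffle satisfies (H1), and its three-card transition matrix has norm at most $e^{-\gamma}$ on functions of mean zero, where $0<\gamma\le1$. Then $\operatorname{sep}(t)\le1/n$ for $n\ge n_0(\alpha)$ and $t\ge C(\alpha)\gamma^{-1}\log n$.*

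*Proof.* Regard $\lceil1/\gamma\rceil$ steps as one switch shuffle, whose switches are those of the first step. This reduces the claim to $\gamma=1$.

The three-card distance at time $T$ is at most $n^{3/2}e^{-T}$. So (H3) holds with $T=\lceil3\log n\rceil$.

Let $P_2$ be the two-card transition matrix, and let $\Pi$ be the matrix of the same size with all entries $1/(n(n-1))$. Functions of two cards are functions of three, so $\|P_2^{t-1}-\Pi\|\le e^{-(t-1)}$. We have $Z_t=RP_2^{t-1}S$, where

$$
\begin{aligned}
R\big(x,(x',y')\big)&=\sum_y\mathbb P\big(\{x,y\}\in M,\ \sigma x=x',\ \sigma y=y'\big),\\
S\big((x,y),z\big)&=\mathbb P\big(\{x,y\}\in M,\ \sigma x=z\big).
\end{aligned}
$$

Every row sum and column sum of $R$ and $S$ is a sum of probabilities of disjoint events. Hence $\|R\|,\|S\|\le1$, and every entry of $R\Pi S$ is at most $1/(n(n-1))$. For $1\le t\le\log n$, it follows that

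$$\|Z_t\|\le e^{-(t-1)}+\frac1{n-1}\le5e^{-t}.$$

Apply Theorem 4 with parameter $\min(\alpha,1/5)$. $\square$

**Proof of Theorem 3.** Rescale time so that $\gamma=1$. Let each edge $xy$ ring at rate $2w_{xy}$. At each ring, a fair coin decides whether to exchange the two cards. Let $g$ be the permutation at time $1$.

*The switches.* Start with all cards unpaired. At each ring, before tossing the coin, pair the two cards on the edge if neither is already paired. Let $\mathcal N$ be the resulting set of pairs of cards at time $1$.

Suppose $\{a,b\}\in\mathcal N$, and reverse the coin of the ring at which they were paired. This exchanges the later trajectories of $a$ and $b$ and changes no other trajectory. It therefore preserves $\mathcal N$ and replaces $g$ by $g\tau_{\{a,b\}}$. Given the ring times, this operation is a probability-preserving involution on the event $\{a,b\}\in\mathcal N$.

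Put $\sigma=g^{-1}$ and $M=g(\mathcal N)$. The involution preserves $M$ and replaces $\sigma$ by $\sigma\tau_{\{ga,gb\}}$. So $(\sigma,M)$ satisfies (1). By time reversal, $\sigma$ has the same law as $g$. Thus one unit of time of the interchange process is a switch shuffle.

*Hypothesis (H1).* Testing the spectral gap on the indicator of a vertex $x$ gives $\sum_yw_{xy}\ge1-1/n\ge1/2$. So, with probability at least $1-e^{-1}$, some edge at $x$ rings during $[0,1]$.

Condition on the ring times and consider the last such ring. Once the pairing rule has been applied at that ring, at least one of its two cards is paired. With conditional probability at least $1/2$, the coin leaves a paired card at $x$, where it stays until time $1$. Hence $x$ belongs to a pair of $M$ with probability at least $(1-e^{-1})/2>1/5$.

*Conclusion.* By [CLR] and reversibility, the time-one three-card matrix has norm at most $e^{-1}$ on functions of mean zero. Corollary 9 gives $\operatorname{sep}(C\log n)\le1/n$ for $n\ge n_0$, with absolute constants.

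For $2\le n<n_0$, [CLR] gives $\operatorname{sep}(t)\le n!\,e^{-t}$, so the same bound holds after increasing $C$. Submultiplicativity of separation gives the stated dependence on $\varepsilon$. $\square$

## 4. The Thorp shuffle

**Proof of Theorem 2.** Identify the positions with $\mathbb Z/n\mathbb Z$. The switches are the pairs $\{x,x+n/2\}$, so (H1) holds. A card at $x$ moves to $2x+b$, where $b$ is a fair bit. Cards in different switches use independent bits.

Let $\ell=\lfloor\log_2n\rfloor-2$. Just after two cards meet, their positions differ by $\pm1$. After $j$ further steps, the difference has a representative of absolute value at most $2^{j+1}-1$. To meet again they need difference $n/2$, so they cannot meet in the next $\ell$ steps. Thus $Z_t=0$ for $t\le\ell$, which gives (H2).

Now start two cards anywhere. They meet at most once in the first $\ell$ steps. Each pair of bit strings of length $\ell$ therefore has probability at most $2\cdot4^{-\ell}$.

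Since $2^\ell<n$, for each string of the first card there is at most one string of the second that makes them meet at step $\ell+1$. That meeting has probability at most $2\cdot2^{-\ell}\le16/n$. By the Markov property, the same bound holds at every later step.

Put $u=\lceil2\log_2n\rceil$. Starting at time $\ell$, couple three cards with three walks $x\mapsto2x+b$ that use independent bits, until two of the cards meet. The coupling fails within $u$ steps with probability at most $48u/n$.

After $u$ steps, a walk from $x$ is at $2^ux$ plus a uniform element of $\{0,\dots,2^u-1\}$. Modulo $n$, this is within $1/n$ of uniform. Three independent uniform positions are distinct except with probability at most $3/n$.

The three-card distance at time $T=\ell+u$ is therefore $O(\log n/n)$. Theorem 4 applies with $\alpha=1/2$. $\square$

## 5. Riffle and shelf shuffles

In this section $c,C>0$ depend only on $q,\varepsilon$ and may change from line to line. We take $n$ large.

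Let $R_j(x)=\#\{y\le x:\xi_y=j\}$. The pile sizes $R_j(n)$ are determined by the type. If $\xi_x=j$, then

$$\sigma(x)=\begin{cases}\sum_{k<j}R_k(n)+R_j(x)&\text{if pile $j$ is kept},\\[2pt]\sum_{k\le j}R_k(n)+1-R_j(x)&\text{if pile $j$ is reversed}.\end{cases}\tag{6}$$

### 5.1 Words of a given type

Call a type *good* if every $N_{ij}\ge\varepsilon n$. For a good type, put $p(i,j)=N_{ij}/n_i\ge\varepsilon$, where $n_i=\sum_jN_{ij}$. Let $\pi$ be the stationary law of $p$, so that $\varepsilon\le\pi(j)\le1-\varepsilon$. For a pattern $u=u_1\cdots u_k$, put $\pi(u)=\pi(u_1)\prod_{i<k}p(u_i,u_{i+1})$.

Call a word of good type *regular* if, for every interval $I\subseteq[n]$ and every pattern $u$ of length at most $3$,

$$\big|\#\{\text{occurrences of $u$ in }I\}-\pi(u)|I|\big|\le\sqrt{|I|}\,\log n.$$

**Lemma 10.** *Given any good type, $\xi$ is regular with probability at least $1-n^{-10}$.*

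*Proof.* Let $y,z$ be the first and last letters of the type. Generate a word of length $n$ from the Markov chain $p$ started at $y$. Conditioned on having the given type, this word is uniform, as is $\xi$.

Two copies of the chain can be coupled to merge with probability at least $\varepsilon$ at each step. So the number of occurrences of $u$ in $I$ has mean $\pi(u)|I|+O(1)$, and its Doob martingale along $I$ has bounded increments. By Azuma's inequality, the chain violates one of the displayed bounds with probability at most $Cn^2e^{-c\log^2n}$. It remains to show that it has the given type with probability at least $n^{-C}$.

We use the standard Euler-tour argument. Give each state $i$ an independent list of i.i.d. successors with law $p(i,\cdot)$, to be used in order. Consider the following event:

- the first $n_i$ entries of each list $i$ have counts $(N_{ij})_j$;
- entry $n_i$ of each list $i\ne z$ is $z$.

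A multinomial distribution with integer mean vector has its mode there. So this event has probability at least $(n+1)^{-q^2}\varepsilon^q$.

On this event, truncate list $i$ at length $n_i$ and run the chain until it cannot continue. The counts satisfy $\sum_j(N_{ij}-N_{ji})=\mathbf1_{i=y}-\mathbf1_{i=z}$. Hence the chain can stop only at $z$, and only after using every transition into $z$. In particular, it has used the last entry of every other list. All lists are exhausted, so the word has the given type. $\square$

**Lemma 11.** *Any prescription of the letters at up to four positions has probability at least $c$.*

*Proof.* By (R2) and (R3), with probability at least $\varepsilon/2$ the type is good and agrees with any prescribed end letters. Condition on such a type. We impose the interior letters one at a time.

Let $E$ be the event imposed so far, and suppose we next require $\xi_x=j$. For a regular word in $E$, at least $\varepsilon^3n/2$ interior positions $y$ are not yet prescribed and satisfy

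$$|y-x|\ge2,\qquad(\xi_{y-1},\xi_y,\xi_{y+1})=(\xi_{x-1},j,\xi_{x+1}).$$

Exchanging the letters at $x$ and $y$ preserves the type and produces a word in $E\cap\{\xi_x=j\}$. Each resulting word arises from at most $n$ pairs $(\xi,y)$. So, conditionally on the type,

$$\mathbb P(E,\ \xi_x=j)\ge\tfrac12\varepsilon^3\big(\mathbb P(E)-n^{-10}\big).$$

Apply this at most four times. $\square$

### 5.2 Switches and separation of cards

We obtain switches from local exchanges of letters, in the spirit of [JM]. Choose a uniform residue modulo $4$, independently of $\xi$. For each $x\in[2,n-2]$ in that residue class, put $\{x,x+1\}$ in $M$ if

$$\xi_{x-1}\xi_x\xi_{x+1}\xi_{x+2}\in\{1121,\ 1211\}.$$

These windows are disjoint. Exchanging the two middle letters preserves both the type and $M$. By (6), it replaces $\sigma$ with $\sigma\tau_{\{x,x+1\}}$. Thus (1) holds, and Lemma 11 gives (H1).

**Lemma 12.** *There is $\delta>0$ such that, for $1\le t\le\delta\log n$, each of the following events has probability at most $Ce^{-ct}$:*

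- *two specified cards are within distance $n^{0.9}$ at time $t$;*
- *a specified card is within distance $n^{0.9}$ of $0$ or $n+1$ at time $t$.*

*Proof.* The *history* of a card is the sequence of letters it has received. Cards with the same history occupy an interval, which we call a *packet*. Packets appear in a deterministic order of histories: first by the latest letter, and then by the previous order or its reverse, according to that letter's pile. Call the first and last histories *extreme*.

Choose $\delta\le1$ with $(\varepsilon/2)^{\delta\log n}\ge n^{-0.1}$. Except with probability $2tn^{-\varepsilon}\le Ce^{-ct}$, the first $t$ words are all regular. In that case, by induction, all $q^t$ packets have size at least $(\varepsilon/2)^tn\ge n^{0.9}$. Two close cards must then have equal or consecutive histories, and a card close to an end must have an extreme history.

By Lemma 11, given the past, a card receives a specified letter with probability at most $1-c$. Likewise, two cards receive the same letter with probability at most $1-c$. This handles extreme histories and equal histories.

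Suppose the histories are consecutive, and let $u$ be the last step at which their letters differ. They were already consecutive at time $u$, so both were extreme at time $u-1$. Their letters agree at steps $u+1,\dots,t$. Summing over $u$, this has probability at most $2t(1-c)^{t-1}$. $\square$

Cards meet only when they are adjacent, and a card has at most two neighbours. So Lemma 12 and (2) give (H2).

Call a triple $\mathbf x=(x_1,x_2,x_3)$ *spread* if the points $0,x_1,x_2,x_3,n+1$ are at mutual distances greater than $n^{0.9}$. Put $t_0=\lfloor\delta\log n\rfloor$. By Lemma 12 and the Markov property, every triple $\mathbf x$ of distinct positions satisfies

$$\mathbb P(X_t\mathbf x\text{ is not spread})\le n^{-c}\qquad(t\ge t_0).\tag{7}$$

### 5.3 Mixing three cards

In Lemmas 13–15 we condition on a fixed good type.

Let $w\ge\sqrt n$ and suppose $[x-w,x+w]\subseteq[1,n]$. Let $I_-$ and $I_+$ be the sets of integers in $[x-w,x-w/2]$ and $[x+w/2,x+w-1]$. Fix a letter $l$.

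Suppose $u\in I_-$, $v\in I_+$ and $\xi_u=\xi_v=\xi_{v+1}=l$. Let $\Phi_{uv}\xi$ be the word obtained by deleting the letter at $v$ and inserting an $l$ just after $u$. We call this an *$l$-shift at $x$ of width $w$*. It preserves the type, moves the letter at $x$ to $x+1$, and only rearranges letters in $(x-w,x+w)$.

**Lemma 13.** *Let $F,F'$ be $[0,1]$-valued functions of words. Suppose $F'(\Phi_{uv}\xi)=F(\xi)$ for every $l$-shift at $x$ of width $w$. Then*

$$|\mathbb EF-\mathbb EF'|\le Cw^{-1/2}\log n.$$

*Proof.* The map $\Phi_{uv}$ is a type-preserving bijection between

$$E_{uv}=\{\xi_u=\xi_v=\xi_{v+1}=l\}\quad\text{and}\quad E'_{uv}=\{\xi_u=\xi_{u+1}=\xi_{v+1}=l\}.$$

Hence

$$\mathbb E\Big[F\sum_{u,v}\mathbf1_{E_{uv}}\Big]=\mathbb E\Big[F'\sum_{u,v}\mathbf1_{E'_{uv}}\Big].$$

Each sum is the product of a count of $l$ and a count of $ll$. On regular words, both sums equal

$$\pi(l)\,\pi(ll)\,|I_-||I_+|\,\big(1+O(w^{-1/2}\log n)\big).$$

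On all words they are at most $|I_-||I_+|$. Divide by $\pi(l)\pi(ll)|I_-||I_+|$ and use Lemma 10. $\square$

The next lemma says that nearby triples can be merged in one step.

**Lemma 14.** *If $\mathbf x$ is spread and $\|\mathbf x-\mathbf x'\|_\infty\le n^{0.4}$, then the laws of $\sigma\mathbf x$ and $\sigma\mathbf x'$ are within $Cn^{-0.05}\log n$ in total variation.*

*Proof.* Join $\mathbf x$ to $\mathbf x'$ by at most $3n^{0.4}$ unit coordinate steps, moving each coordinate monotonically. Consider one such step, between $\mathbf y$ and $\mathbf y+e_i$. For a set $S$ of triples and a letter $j$, put

$$F=\mathbf1\{\xi_{y_i}=j,\ \sigma\mathbf y\in S\},\qquad F'=\mathbf1\{\xi_{y_i+1}=j,\ \sigma(\mathbf y+e_i)\in S\}.$$

Choose $l\ne j$ and use $l$-shifts at $y_i$ of width $n^{0.9}/2$. The new value of $R_j(y_i+1)$ equals the old value of $R_j(y_i)$. The letters and counts at the other two marked positions are unchanged. By (6), Lemma 13 applies.

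Summing over $j$ bounds the cost of one coordinate step by $Cn^{-0.45}\log n$. Now sum over the steps. $\square$

Distant triples can be brought closer.

**Lemma 15.** *Let $\mathbf x,\mathbf x'$ be spread, and put $D=\|\mathbf x-\mathbf x'\|_\infty$. There is a coupling of two shuffles $\sigma,\sigma'$ such that, with probability at least $1-n^{-c}$,*

$$\|\sigma\mathbf x-\sigma'\mathbf x'\|_\infty\le(1-\varepsilon/2)\max(D,n^{0.4}).$$

*Proof.* Put $w_0=\lfloor n^{0.6}\rfloor$. If $D\le n^{0.6}$, set $z_i=x_i-3w_0$. Otherwise set $z_i=0$. In both cases, each $z_i$ is at distance at least $w_0$ from all coordinates of $\mathbf x$ and $\mathbf x'$. Let $G=(R_j(z_i))_{i\le3,\,j\le q}$.

We claim that

$$\big\|\mathcal L(G,\xi_{x_1},\xi_{x_2},\xi_{x_3})-\mathcal L(G)\otimes\pi^{\otimes3}\big\|_{\rm TV}\le Cn^{-0.1}\log n,\tag{8}$$

and that the same holds for $\mathbf x'$.

Put $h=\lfloor n^{0.2}\rfloor$. Shifts of width $w_0/2$ at positions within $h$ of $x_i$ change neither $G$ nor the letters near the other marked positions. By Lemma 13, advancing one marked position by one therefore changes the joint law by at most $Cn^{-0.3}\log n$.

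So we may replace each $x_i$ by $x_i+u_i$, with the $u_i$ independent and uniform in $\{0,\dots,h-1\}$, at total cost $Cn^{-0.1}\log n$. Given a regular word, the three letters now sampled are independent, and each has law within $Ch^{-1/2}\log n$ of $\pi$. This proves (8).

By (8) and Lemma 10, we can couple $\xi$ and $\xi'$ so that, with probability at least $1-n^{-c}$, both are regular, $G=G'$, and $\xi_{x_i}=\xi'_{x'_i}$ for all $i$. On this event, write $j=\xi_{x_i}$. By (6) and regularity,

$$
\begin{aligned}
|\sigma(x_i)-\sigma'(x_i')|&=|R_j(x_i)-R'_j(x'_i)|\\
&\le(1-\varepsilon)D+\Big(\sqrt{x_i-z_i}+\sqrt{x'_i-z_i}\Big)\log n.
\end{aligned}
$$

The last term is at most $5n^{0.3}\log n$ if $D\le n^{0.6}$, and at most $2\sqrt n\log n$ otherwise. In both cases it is at most $(\varepsilon/2)\max(D,n^{0.4})$. $\square$

**Proof of Theorem 1.** It remains to verify (H3). Couple two copies of the three-card chain, from arbitrary starting triples, in three stages.

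1. Run them independently for $t_0$ steps.
2. For the next $\lceil(2/\varepsilon)\log n\rceil$ steps, use a common type. Apply Lemma 15 whenever that type is good and both triples are spread.
3. In one final step, use a common type and the maximal coupling.

Whenever Lemma 15 does not apply in stage 2, draw the two words independently given the type.

Each copy has the correct marginal law. By (7), (R2) and Lemma 15, outside an event of probability $O(n^{-c}\log n)$ every contraction in stage 2 succeeds, and that stage ends with spread triples at distance at most $n^{0.4}$. By (R2) and Lemma 14, they then merge in stage 3 except with probability $n^{-c}$.

The uniform law is stationary, so (H3) holds for some $\alpha>0$ and $T=O(\log n)$. Apply Theorem 4. $\square$

### 5.4 Admissible examples

**Markov words.** Let $\xi$ be a stationary Markov chain with a fixed transition matrix whose entries are all positive. Conditions (R1) and (R3) are immediate, and Azuma's inequality gives (R2) for large $n$. This includes all clumpy and dealer riffles, symmetric or not. It also includes shelf machines in which the choice of shelf and side depends on the previous choice.

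**Arbitrary cuts with clumping.** Fix $\lambda,\delta>0$. Draw the cut size $k$ from any law that gives $[\delta n,(1-\delta)n]$ probability at least $1-n^{-\delta}$. Given $k$, choose an interleaving with probability proportional to $\lambda^{\#\text{runs}}$. Condition (R1) is clear.

Fix $k$ in this range and fix the two end letters. The number $r$ of runs of $1$ then determines the number $r'$ of runs of $2$, with $|r-r'|\le1$. The total weight of these words is

$$\lambda^{r+r'}\binom{k-1}{r-1}\binom{n-k-1}{r'-1}.$$

Increasing $r$ by one multiplies this by $\lambda^2(k-r)(n-k-r')/(rr')$. For a small constant $b>0$, that ratio is at least $2$ when $r\le2bn$, and at most $1/2$ when $r\ge\min(k,n-k)-2bn$. Hence $bn\le r\le\min(k,n-k)-bn$ except with exponentially small probability.

Since $N_{11}=k-r$, $N_{22}=n-k-r'$ and $N_{12},N_{21}\ge r-1$, this gives (R2). For $r$ in this range, the four choices of end letters have weights within a constant factor of one another, which gives (R3).

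**Scope.** Theorems 1 and 2 determine the order of the mixing time. The constants in our proofs are large, and we do not prove cutoff.
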